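\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[The first eigenvalue of a polarized manifold]{The first eigenvalue
of a polarized manifold\\ and coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
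  We study the supremum of the first eigenvalue of the Laplacian over
  the K\"ahler metrics in a fixed polarization. We show that it is the
  limit of the normalized conformal eigenvalues of complete
  intersection curves of large degree, and that it does not change if
  the volume form is decoupled from the metric. It follows that a
  K\"ahler--Einstein Fano manifold with holomorphic vector fields
  maximizes the first eigenvalue in its class if and only if it has a
  Hermitian symmetric factor. In particular the bound $\la_1\le 2$,
  obtained for Hermitian symmetric spaces by means of coadjoint
  orbitopes, fails on every flag manifold without such a factor.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a compact connected complex manifold of dimension $n$ and
let $L$ be an ample line bundle on $M$. For a K\"ahler form $\om$ denote
by $\la_1(\om)$ the first positive eigenvalue of the Laplacian, and set
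\[
  \Lambda(M,L):=\sup\{\la_1(\om):\ \om \text{ K\"ahler},\
  [\om]=2\pi c_1(L)\}.
\]
For curves, finding this number is Hersch's problem \cite{hersch,yy}.
Bourguignon, Li and Yau \cite{bly} proved that it is finite in every
dimension and computed it for projective space. They move a map to
projective space by an automorphism until the momentum map has mean
zero. The method was extended to Grassmannians by Arezzo, Ghigi and Loi
\cite{agl} and to all flag manifolds by Biliotti and Ghigi \cite{bg}.
There the possible means fill the interior of the convex hull of a
coadjoint orbit, and this is the origin of the \emph{coadjoint
orbitopes} studied by Biliotti, Ghigi and Heinzner in \cite{bgh}.

The geometric outcome of \cite{bg} is that on a Hermitian symmetric
space of compact type every K\"ahler form in $2\pi c_1$ has
$\la_1\le 2$, the value of the K\"ahler--Einstein metric. The orbitope
is available for every flag manifold, so one asks whether the bound is
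too. There is evidence in its favour: Apostolov, Jakobson and Kokarev
\cite{ajk} showed that a homogeneous K\"ahler--Einstein metric is always
a critical point of $\la_1$ in its class. See also \cite{pp} for a
comparison of invariant metrics in different classes, and \cite{kokarev}
for upper bounds on higher eigenvalues. What these works do not provide
is a way of constructing K\"ahler metrics with large $\la_1$.

We give such a construction, and it is exact: it reduces the problem in
any dimension to Hersch's problem on curves. For a compact Riemann
surface $C$ let $\Lambda_1(C)$ be the supremum of
$\la_1\cdot\operatorname{Area}$ over its conformal metrics. Let
$\mathcal C_k$ be the set of curves $C\subset M$ for which there is a
chain $C=M_1\subset\dots\subset M_n=M$, with $M_{j-1}$ the smooth zero
divisor of a section of $L^{k_j}$ on $M_j$ and all $k_j\ge k$. Put
$V=(2\pi)^nL^n$. For a positive $(n-1,n-1)$-form $\Omega$ and a
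probability measure $\mu$ put
\begin{equation}\label{def-la}
  \E_\Omega(f):=\frac1V\int_M i\partial f\wedge\db f\wedge\Omega,
  \qquad
  \la(\Omega,\mu):=\inf_f\frac{\E_\Omega(f)}{\Var_\mu (f)},
\end{equation}
where $f$ runs over the smooth real functions of nonzero variance. Thus
$\la_1(\om)=2n\,\la(\om^{n-1},\om^n/V)$. In \S\ref{curves} we prove the
following.

\begin{teo}\label{main}
  If $n\ge2$, then
  \[
    \Lambda(M,L)
    =2n\,\sup\la(\om_1\wedge\dots\wedge\om_{n-1},\mu)
    =\frac n{2\pi}\,\lim_{k\to\infty}\ \sup_{C\in\mathcal C_k}
      \frac{\Lambda_1(C)}{\deg_L C}.
  \]
  In the middle term $\om_1,\dots,\om_{n-1}$ are arbitrary K\"ahler
  forms in $2\pi c_1(L)$ and $\mu$ is an arbitrary smooth positive
  probability measure.
\end{teo}

So the $n-1$ factors in the Dirichlet integral and the volume form can
be chosen independently of each other. The proof has two halves. In
\S\ref{restriction} we show that the eigenvalue in \eqref{def-la} does
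not drop, asymptotically, when we pass to Donaldson's hypersurfaces of
large degree. In \S\ref{cone} we show that any K\"ahler metric on a
hypersurface of large degree gives one on $M$ with almost no loss in the
normalized first eigenvalue.

The new freedom puts strong restrictions on a maximal metric. In
\S\ref{maximal} we derive from it a tensor equation for the first
eigenfunctions (Theorem \ref{structure}), whereas the criticality
condition of \cite{ajk} is a single scalar equation. This leads to our
second main result, which answers the question above. Recall that a
K\"ahler--Einstein metric in $2\pi c_1(M)$ has $\la_1=2$ as soon as $M$
has a nonzero holomorphic vector field.

\begin{teo}\label{main-2}
  Let $M$ be a K\"ahler--Einstein Fano manifold with a nonzero
  holomorphic vector field, for example a flag manifold. Then
  $\la_1(\om)\le2$ for every K\"ahler form $\om\in2\pi c_1(M)$ if and
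  only if $M\cong Y\times M'$, where $Y$ is a Hermitian symmetric space
  of compact type and positive dimension, and $M'$ may be a point.
\end{teo}

The ``if'' part is the argument of \cite{bg}; the ``only if'' part is
new. The proof is in \S\ref{orbits}. In the last section we use Theorem
\ref{main} to compute $\Lambda$ for all manifolds fibred over $\PP^1$
with sufficiently small fibres.

Two questions are left open. We do not determine the value of $\Lambda$
on a non-symmetric flag manifold. Moreover our construction uses
divisors, and we do not know whether the first equality of Theorem
\ref{main} holds for irrational K\"ahler classes.

\section{Preliminaries from spectral geometry}\label{prelim}

We write $\om=ig_{j\bar k}dz^j\wedge d\bar z^k$ and
$\Box f=\tr_\om\ddb f=g^{j\bar k}f_{j\bar k}$. Subscripts denote
covariant derivatives. The Riemannian metric is
$g=2g_{j\bar k}dz^jd\bar z^k$ and the Laplacian is $-2\Box$. For a real
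function $f$ set $\eta_f:=i\partial f\wedge\db f$. Then
\begin{equation}\label{eta}
  n\,\eta_f\wedge\om^{n-1}=|\partial f|^2\om^n
  =\tfrac12|\nabla f|^2\om^n,
  \qquad \ddb\,\eta_f=-(\ddb f)^2 .
\end{equation}

Set $\alpha=2\pi c_1(L)$. A pair $(\Omega,\mu)$ is \emph{admissible} if
$\Omega$ is a product of $n-1$ K\"ahler forms in $\alpha$ and $\mu$ is a
smooth positive probability measure. In this case $\la(\Omega,\mu)$ is
the first positive eigenvalue of an elliptic operator. Since $\Omega$ is
closed, the bilinear form of $\E_\Omega$ is
\begin{equation}\label{bilinear}
  \E_\Omega(f,\psi)=-\frac1V\int_M f\,\ddb\psi\wedge\Omega .
\end{equation}
We put
\[
  S(M):=\frac{\Lambda(M,L)}{2n},\qquad
  R(M):=\sup\{\la(\Omega,\mu):(\Omega,\mu)\text{ admissible}\}.
\]
Submanifolds are always polarized by the restriction of $L$. Clearly
$S(M)\le R(M)$. On a curve $\Omega=1$ and $V\mu$ is a K\"ahler form in
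$\alpha$, so
\begin{equation}\label{curve-case}
  R(C)=S(C)=\frac{\Lambda_1(C)}{4\pi\deg_LC}.
\end{equation}
The problem of maximizing over $\mu$ for a fixed Dirichlet form is
studied in \cite{ks}.

\begin{lemma}\label{degenerate}
  If $(\Omega,\mu_0)$ is admissible and $\mu$ is a smooth nonnegative
  probability measure, then $\la(\Omega,\mu)\le R(M)$.
\end{lemma}
\begin{proof}
  If $\int f\,d\mu=0$, the Poincar\'e inequality gives
  $\int f^2d\mu_0\le A\,\E_\Omega(f)$ with $A$ independent of $f$. So
  for $\mu_t=(1-t)\mu+t\mu_0$ we have
  $\la(\Omega,\mu_t)^{-1}\le\la(\Omega,\mu)^{-1}+At$. Let $t\to0$.
\end{proof}

We recall the balancing theorem and the upper bound that it yields.

\begin{teo}[\cite{bg}]\label{balance}
  Let $K$ be a compact connected simple Lie group, $G=K^{\C}$, and let
  $Y$ be the closed $G$-orbit in the projective space of a nontrivial
  irreducible representation, with momentum map $\Phi:Y\to\mathfrak k$.
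  Let $\nu$ be a probability measure on $Y$ that vanishes on hyperplane
  sections. Then every interior point of the orbitope
  $\operatorname{conv}\Phi(Y)$ has the form $\int_Y\Phi(ay)\,d\nu(y)$
  for some $a\in G$.
\end{teo}

The origin is an interior point of this orbitope, see \cite{bgh}.

\begin{prop}[cf. \cite{bly,agl,bg}]\label{upper}
  Let $Y$ be an irreducible Hermitian symmetric space of compact type of
  dimension $m$, with K\"ahler form $\theta=\Ric\theta$. Let
  $\pi:M\to Y$ be holomorphic and surjective. Then for every K\"ahler
  form $\om\in\alpha$
  \[
    \la_1(\om)\le\frac{2n}{m}\,
    \frac{\pi^*[\theta]\cdot\alpha^{n-1}}{\alpha^n}.
  \]
  If equality holds, then for some $a\in G$ the components of
  $\Phi\circ a\circ\pi$ are first eigenfunctions of $\om$.
\end{prop}
\begin{proof}
  Rescale $\Phi$ so that $|\Phi|=1$. Its components $\Phi_b$ in an
  orthonormal basis satisfy $\Box_\theta\Phi_b=-\Phi_b$. The form
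  $\sum\eta_{\Phi_b}$ is invariant and has trace $1$, so it equals
  $\theta/m$. Apply Theorem \ref{balance} to $\nu=\pi_*(\om^n/V)$ to
  find $a$ such that the functions $f_b=\Phi_b\circ a\circ\pi$ have mean
  zero. We have $\sum f_b^2=1$ and $\sum\eta_{f_b}=(a\pi)^*\theta/m$.
  Add up the Rayleigh inequalities for the $f_b$.
\end{proof}

\section{Restriction to hypersurfaces}\label{restriction}

In this section $n\ge 2$. We fix a K\"ahler form $\om\in\alpha$ and a
Hermitian metric on $L$ with curvature $\om$. The letter $A$ denotes
positive constants independent of $k$. We use the K\"ahler case of
Donaldson's theorem on quantitative transversality.

\begin{teo}[\cite{donaldson}, see also \cite{auroux}]\label{don}
  There is $\delta>0$ such that for every large $k$ there is a
  holomorphic section $s$ of $L^k$ with
  \[
    |s|\le1,\qquad |s|+k^{-1/2}|\nabla s|\ge\delta
    \qquad\text{on } M .
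  \]
\end{teo}

Let $D=D_k$ be the zero divisor of $s$. It is smooth, and it is
connected by the Lefschetz theorem. Let $\rho$ be the distance from $D$.

\begin{lemma}\label{tube}
  There is $r>0$, independent of $k$, with the following properties.
  \begin{enumerate}
  \item[(a)] The normal exponential map identifies
    $N:=\{\rho<2rk^{-1/2}\}$ with a disc bundle $p:N\to D$. It distorts
    the connection metric of the normal bundle by a factor at most $A$.
  \item[(b)] $A^{-1}\min(1,k^{1/2}\rho)\le|s|\le Ak^{1/2}\rho$.
  \item[(c)] $(2\pi/k)[D_k]\to\om$ in the sense of currents.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For the metric $k\om$, every point of $M$ has a holomorphic chart of
  fixed radius, with a frame of $L^k$, in which both metrics have
  bounded geometry uniformly in $k$. By the Cauchy estimates the
  derivatives of $s$ of each order are uniformly bounded in these
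  charts. At a point where $|s|\le\delta/2$, the complex linear form
  $\nabla s$ has norm at least $\delta/2$. The implicit function theorem
  therefore applies with uniform constants. It shows that in a ball of
  fixed radius around a point of $D$ the zero set is a single graph with
  bounded derivatives. It also shows that a point where $|s|$ is small
  enough lies at distance at most $A|s|$ from $D$. Scaling back gives
  (a) and (b). These imply $\int_M|\log|s||\,\om^n\le A$, and (c)
  follows from the formula $\ddb\log|s|^2=2\pi[D]-k\om$.
\end{proof}

Denote by $\|\cdot\|$ the $L^2$ norm on $M$ for $\om^n$, and by
$\|\cdot\|_D$ the $L^2$ norm on $D$ for $k^{-1}\om^{n-1}$. Set
$N':=\{\rho<rk^{-1/2}\}$. For a function $f$ on $D$ put
$\tilde f:=f\circ p$. The normal discs have area comparable to $1/k$, so
\begin{equation}\label{lift}
  \int_N|\tilde f|^2\le A\|f\|_D^2,\qquad
  \int_N|\nabla\tilde f|^2\le A\|\nabla f\|_D^2,\qquad
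  \|f\|_D^2\le A\int_{N'}|\tilde f|^2 .
\end{equation}

The main point is that nearby sheets of $D$ are well connected inside
$D$. We express this by an extension lemma. Its proof is a quantitative
version of the classical deduction of the connectedness of $D$ from
$H^1(M,L^{-k})=0$.

\begin{lemma}\label{extension}
  For every smooth real function $f$ on $D$ there is a smooth real
  function $u$ on $M$ such that
  \begin{gather*}
    \|u\|\le A\|f\|_D,\qquad \|\nabla u\|\le A\|\nabla f\|_D,\\
    \int_{N'}|u-\tilde f|^2\le
    Ak^{-1/2}\bigl(\|f\|_D^2+\|\nabla f\|_D^2\bigr).
  \end{gather*}
\end{lemma}
\begin{proof}
  It is enough to find a complex valued $u$ and take its real part. Let
  $\chi$ be a cut-off function supported in $N$, equal to $1$ on $N'$,
  with $|\nabla\chi|\le Ak^{1/2}$. Then $b:=\tilde f\,\db\chi/s$ is a
  smooth $(0,1)$-form with values in $L^{-k}$, and
  $\db b=\db\tilde f\wedge\db\chi/s$. By Lemma \ref{tube} (b) and
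  \eqref{lift}
  \[
    \|b\|^2\le Ak\|f\|_D^2,\qquad \|\db b\|^2\le Ak\|\nabla f\|_D^2 .
  \]
  The Bochner--Kodaira--Nakano identity \cite[Ch.~VII]{demailly} gives
  \[
    \|\db\sigma\|^2+\|\db^*\sigma\|^2\ge k(n-q)\|\sigma\|^2
  \]
  for $(0,q)$-forms $\sigma$ with values in $L^{-k}$. Write
  $b=\db v+\gamma$ with $\db^*\gamma=0$. Then $\|\db v\|\le\|b\|$ and
  $\db\gamma=\db b$. Using the inequality for $q=0$ and for $q=1<n$ we
  get
  \[
    \|v\|\le A\|f\|_D,\qquad \|\gamma\|\le A\|\nabla f\|_D .
  \]
  Set $u:=\chi\tilde f-sv$. Then $\db u=\chi\db\tilde f+s\gamma$. On a
  compact K\"ahler manifold $\|du\|^2=2\|\db u\|^2$. Since $|s|\le1$,
  the first two estimates follow.

  On $N'$ the function $w:=u-\tilde f$ equals $-sv$. Hence
  \begin{equation}\label{w}
    \int_{N'}\frac{|w|^2}{k\rho^2}\le A\|f\|_D^2,\qquad
    \int_{N'}|\nabla w|^2\le A\|\nabla f\|_D^2 .
  \end{equation}
  For a smooth function $w$ on the unit disc and $\ell\ge1$ one has
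  \begin{equation}\label{disc}
    \int|w|^2\le A\ell\int|\nabla w|^2+\frac A\ell\int\frac{|w|^2}{|z|^2}.
  \end{equation}
  Indeed, on some circle of radius $t_0\in[e^{-\ell},1]$ the mean of
  $|w|^2$ is at most $(2\pi\ell)^{-1}\int|w|^2/|z|^2$. Moreover
  \[
    |w(te^{i\vartheta})-w(t_0e^{i\vartheta})|^2\le|\log(t/t_0)|
    \int_0^1|\nabla w(\tau e^{i\vartheta})|^2\,\tau\,d\tau ,
  \]
  and integrating this over the disc gives \eqref{disc}. Now rescale
  \eqref{disc} to the normal discs of $N'$, integrate over $D$ and use
  \eqref{w}. We get
  $\int_{N'}|w|^2\le A\ell k^{-1}\|\nabla f\|_D^2+A\ell^{-1}\|f\|_D^2$.
  Take $\ell=k^{1/2}$.
\end{proof}

\begin{prop}\label{down}
  Let $(\Omega,\mu)$ be admissible, $\Omega=\om\wedge\Theta$ with
  $\Theta=\om_2\wedge\dots\wedge\om_{n-1}$, and write $\mu=h\om^n$. Let
  $\mu_k$ be the probability measure on $D_k$ proportional to
  $h\om^{n-1}$. Then
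  \[
    \liminf_{k\to\infty}\la(\Theta|_{D_k},\mu_k)\ge\la(\Omega,\mu).
  \]
\end{prop}
\begin{proof}
  The volume of $D_k$ is $V_k=kV/2\pi$. Let $\E_k$ be the Dirichlet form
  of $\Theta|_{D_k}$, normalized by $V_k$. Since $\Theta$ is a product
  of K\"ahler forms on $M$, $\E_k(f)$ is comparable to
  $\|\nabla f\|^2_{D_k}$ uniformly in $k$. By Lemma \ref{tube} (c),
  $\mu_k\to\mu$ weakly and $\E_k(\psi)\to\E_\Omega(\psi)$ for
  $\psi\in C^\infty(M)$.

  Pass to a subsequence along which the eigenvalues converge to their
  lower limit $\la_\infty$, which we may assume finite. Let $f_k$ be
  first eigenfunctions with mean $0$ and variance $1$ for $\mu_k$. Their
  extensions $u_k$ given by Lemma \ref{extension} are bounded in
  $W^{1,2}(M)$. So a subsequence converges in $L^2$ to some
  $f\in W^{1,2}(M)$. If $\psi\in C^\infty(M)$, then
  $\psi-\psi\circ p=O(k^{-1/2})$ on $N'$. Hence \eqref{lift} and Lemma
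  \ref{extension} give
  \[
    \limsup_{k\to\infty}\|f_k-\psi\|_{D_k}\le A\|f-\psi\| .
  \]
  Approximating $f$ by smooth functions we deduce that
  $\int f\,d\mu=0$ and $\int f^2d\mu=1$. In the same way, for every
  smooth $(n-1,n-1)$-form $\Xi$ on $M$,
  \[
    \frac1{V_k}\int_{D_k}f_k\,\Xi\longrightarrow
    \frac1V\int_Mf\,\Xi\wedge\om .
  \]
  Take $\Xi=\ddb\psi\wedge\Theta$. By \eqref{bilinear} we get
  $\E_k(f_k,\psi)\to\E_\Omega(f,\psi)$. Therefore the inequality
  $\E_k(f_k)\ge2\E_k(f_k,\psi)-\E_k(\psi)$ yields
  \[
    \la_\infty\ge2\E_\Omega(f,\psi)-\E_\Omega(\psi).
  \]
  Letting $\psi\to f$ in $W^{1,2}$ we obtain
  $\la_\infty\ge\E_\Omega(f)\ge\la(\Omega,\mu)$.
\end{proof}

\section{Degeneration to a cone}\label{cone}

In this section $n\ge2$ and $D$ is the smooth zero divisor of an
arbitrary holomorphic section $s$ of $L^k$. The goal is the following
estimate.

\begin{prop}\label{up}
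  There is a constant $A_n$, depending only on $n$, such that
  \[
    \frac1{S(M)}\le\frac1{S(D)}+\frac{A_n}k .
  \]
\end{prop}

Fix a K\"ahler form $\om_D\in\alpha|_D$. It extends to a K\"ahler form
$\om\in\alpha$ on $M$; we recall the argument, for which see \cite{cgz}.
Write $\om_D=\om'|_D+\ddb\varphi$ with $\om'\in\alpha$ K\"ahler, and
extend $\varphi$ smoothly to $M$. For large $B$ the function
$\varphi+B|s|^2$ is strictly $\om'$-plurisubharmonic near $D$, where
$|s|$ is taken in the metric of curvature $k\om'$. The function
$B'+(2k)^{-1}\log|s|^2$ is strictly $\om'$-plurisubharmonic on $M$. For
large $B'$ their regularized maximum is a potential for the extension.

From now on give $L$ the metric with curvature $\om$. For $\eps>0$ set
\[
  \om_\eps:=\om+\frac1k\,\ddb\log(\eps^2+|s|^2),\qquad
  x:=\frac{\eps^2}{\eps^2+|s|^2},\qquad t:=\log|s|^2 .
\]
Forms of this kind are used to concentrate mass in \cite{dp}. Outside
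$D$ we have $\ddb t=-k\om$ and
\begin{equation}\label{om-eps}
  \om_\eps=x\,\om+\frac1k\,x(1-x)\,i\partial t\wedge\db t .
\end{equation}
The associated symmetric tensor is
$g_\eps=xg+\frac2k\,x^2|\nabla s/\eps|^2$ on all of $M$. So $\om_\eps$
is a K\"ahler form in $\alpha$.

We first show that functions of bounded energy do not concentrate in the
region that collapses as $\eps\to0$.

\begin{lemma}\label{hardy}
  There is $A$, independent of $\eps$, such that for all smooth $f$ and
  all $0<\delta\le1/4$
  \[
    \int_{\{x<\delta\}}f^2\,\om_\eps^n\le
    A\delta\int_M\bigl(f^2+|\nabla f|^2\bigr)\,\om_\eps^n .
  \]
\end{lemma}
\begin{proof}
  All operators, norms and integrals refer to $\om_\eps$. By
  \eqref{om-eps}, $\om_\eps=x\om$ on the kernel of $\partial t$. Hence
  outside $D$
  \[
    -\Box t=k\tr_{\om_\eps}\om\ge\frac{k(n-1)}x,\qquad
    |\partial t|^2\le\frac k{x(1-x)} .
  \]
  If $u$ is supported in $\{x\le1/2\}$, integration by parts gives
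  \[
    k(n-1)\int\frac{u^2}x\le-\int u^2\,\Box t\le
    2\Bigl(\int|\partial u|^2\Bigr)^{1/2}
    \Bigl(2k\int\frac{u^2}x\Bigr)^{1/2}.
  \]
  Thus $\int u^2/x\le(8/k)\int|\partial u|^2$. Apply this to
  $u=\zeta(x)f$, where $\zeta=1$ on $[0,1/4]$ and $\zeta=0$ on
  $[1/2,1]$, and note that
  $|\partial x|^2=x^2(1-x)^2|\partial t|^2\le k$.
\end{proof}

Next we describe the limit. Let $p:E\to D$ be the total space of
$L^k|_D$, let $z$ be the tautological section of $p^*E$, and put
$x=(1+|z|^2)^{-1}$. Consider on $E$ the metric of Calabi type
\[
  g_0:=x\,p^*g_D+\frac2k\,x^2|\nabla z|^2 .
\]
Let $\vartheta$ be the angle in the fibres and let $\sigma$ be the
normalized volume of $\om_D$. The normalized volume of $g_0$ is
\[
  d\nu=n\,x^{n-1}dx\,\frac{d\vartheta}{2\pi}\,d\sigma .
\]
The total volume of $g_0$ is $V/n!$, the same as that of $g_\eps$.
Moreover
\begin{equation}\label{gradient}
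  |\nabla f|^2_{g_0}=\frac1x|\nabla^Hf|^2_{g_D}+k\,Q(f),\qquad
  Q(f):=2x(1-x)f_x^2+\frac{f_\vartheta^2}{2x(1-x)},
\end{equation}
where $\nabla^H$ is the horizontal derivative for the Chern connection.

\begin{lemma}\label{model}
  There is $A_n$, depending only on $n$, such that for every
  $f\in W^{1,2}_{loc}(E)\cap L^2(\nu)$ of finite energy
  \[
    \Var_\nu(f)\le\Bigl(\frac{n-1}{n\,\la_1(\om_D)}+\frac{A_n}k\Bigr)
    \int_E|\nabla f|^2_{g_0}\,d\nu .
  \]
\end{lemma}
\begin{proof}
  On a single fibre we have
  \begin{equation}\label{fibre}
    \inf_{c\in\R}\int(f-c)^2x^{n-2}\,dx\,d\vartheta\le
    A_n\int Q(f)\,x^{n-1}\,dx\,d\vartheta .
  \end{equation}
  To see this, let $f_0(x)$ be the angular mean of $f$. Wirtinger's
  inequality takes care of $f-f_0$. For $u=f_0-f_0(1/2)$ we use Hardy's
  inequality
  \[
    \int_0^{1/2}u^2x^{n-2}dx\le\frac4{(n-1)^2}\int_0^{1/2}(u')^2x^n\,dx,
  \]
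  and for $x\ge1/2$ the bound
  $u(x)^2\le|\log(2-2x)|\int_{1/2}^1(1-y)\,u'(y)^2dy$. This proves
  \eqref{fibre}.

  The optimal $c$ in \eqref{fibre} is the mean $\bar f$ of $f$ for the
  probability measure $(n-1)x^{n-2}dx\,d\vartheta/2\pi$. Denote by $I_H$
  and $I_V$ the integrals against $\nu$ of the two terms of
  $|\nabla f|^2_{g_0}$ in \eqref{gradient}. Since $x\le1$,
  \eqref{fibre} gives $\int(f-\bar f)^2d\nu\le A_nI_V/k$.

  Parallel transport preserves the measures on the fibres. So
  $\bar f\in W^{1,2}(D)$, and $\nabla\bar f$ is the mean of
  $\nabla^Hf$. By Jensen's inequality
  $\int_D|\nabla\bar f|^2d\sigma\le\frac{n-1}nI_H$. Therefore
  \[
    \Var_\nu(f)^{1/2}\le
    \Bigl(\frac{(n-1)I_H}{n\,\la_1(\om_D)}\Bigr)^{1/2}
    +\Bigl(\frac{A_nI_V}k\Bigr)^{1/2},
  \]
  and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{up}]
  Parallel transport along normal geodesics identifies $L^k$ near $D$
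  unitarily with the pull-back of $E$. In this way $s$ becomes a map to
  $E$, which is a diffeomorphism near $D$. Let $\iota$ be its inverse
  and set $\iota_\eps(z):=\iota(\eps z)$. Then
  $s\circ\iota_\eps=\eps z$, and $\iota_\eps\to p$ smoothly on compact
  sets as $\eps\to0$. From the formula for $g_\eps$ it follows that
  $\iota_\eps^*g_\eps\to g_0$ uniformly on compact sets. For fixed
  $\delta>0$ and small $\eps$, the map $\iota_\eps$ identifies the
  compact sets $\{x\ge\delta\}$ of $E$ and of $M$.

  Choose a sequence $\eps\to0$ along which $\la_1(\om_\eps)$ converges
  to some $\la_0\le\Lambda(M,L)$. Let $f_\eps$ be first eigenfunctions
  of variance $1$. A subsequence of $f_\eps\circ\iota_\eps$ converges
  weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$ to a function
  $f$ on $E$ with $\int|\nabla f|^2d\nu\le\la_0$. By Lemma \ref{hardy}
  no $L^2$ mass is lost, so $\int f\,d\nu=0$ and $\int f^2d\nu=1$. Lemma
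  \ref{model} gives
  \[
    \frac1{\Lambda(M,L)}\le\frac1{\la_0}\le
    \frac{n-1}{n\,\la_1(\om_D)}+\frac{A_n}k .
  \]
  Multiply by $2n$ and take the infimum over $\om_D$.
\end{proof}

\section{The role of complete intersection curves}\label{curves}

\begin{proof}[Proof of Theorem \ref{main}]
  Put $T_k:=\sup\{S(C):C\in\mathcal C_k\}$. This sequence is
  nonincreasing; let $T$ be its limit. By \eqref{curve-case} the theorem
  says that $S(M)=R(M)=T$. We already know that $S(M)\le R(M)$.

  Let $c<R(M)$ and fix $k$. By Proposition \ref{down} there is a smooth
  divisor $M_{n-1}$ of some $L^{k_n}$, with $k_n\ge k$, such that
  $R(M_{n-1})>c$. Repeating this we reach a curve $C\in\mathcal C_k$
  with $S(C)=R(C)>c$. Hence $R(M)\le T$.

  Conversely let $C\in\mathcal C_k$. Applying Proposition \ref{up} along
  the chain that defines $C$ we get
  \[
    \frac1{S(M)}\le\frac1{S(C)}+\frac{A_2+\dots+A_n}k .
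  \]
  Take the infimum over $C$ and let $k\to\infty$. This gives
  $T\le S(M)$.
\end{proof}

The theorem can also be read as information about curves.

\begin{cor}
  The supremum of $\Lambda_1(C)$ over the smooth plane curves of degree
  $d$ is $6\pi d+o(d)$.
\end{cor}
\begin{proof}
  By Proposition \ref{upper} we have $\Lambda(\PP^2,\OO(1))=6$, the
  value of the Fubini--Study metric. So $S(\PP^2)=R(\PP^2)=3/2$. Now use
  Propositions \ref{down} and \ref{up} with $k=d$, and
  \eqref{curve-case}.
\end{proof}

\section{Structure of maximal metrics}\label{maximal}

A K\"ahler form $\om\in\alpha$ is \emph{maximal} if
$\la_1(\om)=\Lambda(M,L)$. By Theorem \ref{main} such a form also
maximizes $\la(\Omega,\mu)$ among all admissible pairs. We apply to this
larger problem the separation argument that goes back to Nadirashvili
\cite{nadirashvili} and to El Soufi and Ilias \cite{esi}.

\begin{teo}\label{structure}
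  Let $n\ge2$ and let $\om$ be maximal. Then there are first
  eigenfunctions $f^1,\dots,f^N$ such that
  \begin{equation}\label{EL}
    \sum_a(f^a)^2=1,\qquad
    \sum_ag^{l\bar m}f^a_{j\bar m}f^a_{l\bar k}
    =\frac{\la_1(\om)}2\sum_af^a_jf^a_{\bar k}.
  \end{equation}
\end{teo}
\begin{proof}
  Let $\mathcal H$ be the first eigenspace, $\mu=\om^n/V$ and
  $\la=\la(\om^{n-1},\mu)$. Suppose that
  $(\om^{n-1}+\tau\Omega',\mu+\tau\mu')$ is admissible for small
  $\tau\ge0$. By first order perturbation theory, the right derivative
  of the eigenvalue at $\tau=0$ is the least eigenvalue on $\mathcal H$
  of the quadratic form
  \[
    q(f)=\frac1V\int_M\eta_f\wedge\Omega'-\la\int_Mf^2\,d\mu' .
  \]
  By Theorem \ref{main} this form is never positive definite. Here
  $\mu'$ can be any smooth signed measure of total mass zero.

  Assume first that $n\ge3$ and let $\varphi$ be a smooth function. Take
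  \[
    \om_1=\om+\sqrt\tau\,\ddb\varphi,\qquad
    \om_2=\om-\sqrt\tau\,\ddb\varphi,\qquad
    \om_j=\om\quad(j\ge3).
  \]
  The product of these forms is exactly $\om^{n-1}+\tau\Omega'$ with
  $\Omega'=-(\ddb\varphi)^2\wedge\om^{n-3}$. Using \eqref{eta} for
  $\varphi$ and for $f$, and integrating by parts, we get
  \[
    \int_M\eta_f\wedge\Omega'
    =-\int_M\eta_\varphi\wedge(\ddb f)^2\wedge\om^{n-3}.
  \]
  Now choose $\varphi=\sum_jm^{-1}\chi_j\cos(m\ell_j)$, where the
  $\chi_j$ have disjoint supports and the $\ell_j$ are smooth real
  functions. As $m\to\infty$, $\eta_\varphi$ tends weakly to
  $\frac12\sum\chi_j^2\eta_{\ell_j}$. Concentrating the $\chi_j^2$ at
  points, we see that the closure of the set of forms $q$ contains the
  convex cone $\mathcal Q$ of all forms
  \[
    f\longmapsto-\sum_j
    \frac{i\xi_j\wedge\bar\xi_j\wedge(\ddb f)^2\wedge\om^{n-3}}{\om^n}(y_j)
    -\la\int_Mf^2\,d\mu' .
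  \]
  Here the sum is finite and $\xi_j$ is a $(1,0)$-covector at
  $y_j\in M$. By continuity the points need not be distinct.

  The positive definite forms make up an open convex cone, which
  therefore does not meet $\mathcal Q$. A separating functional is
  nonnegative on them, so it has the form $q\mapsto\sum_aq(f^a)$ with
  $f^a\in\mathcal H$ not all zero. It is nonpositive on $\mathcal Q$.
  Varying $\mu'$ shows that $\sum(f^a)^2$ is constant, and we normalize
  it to be $1$. Varying $y_j$ and $\xi_j$ shows that
  \[
    \Xi:=\sum_a(\ddb f^a)^2\wedge\om^{n-3}
  \]
  is a semipositive $(n-1,n-1)$-form. It is exact, so
  $\int\Xi\wedge\om=0$ and hence $\Xi=0$.

  Let $H_a$ be the Hermitian endomorphism associated with $\ddb f^a$,
  and let $\sigma_2$ be the second elementary symmetric function of the
  eigenvalues. Diagonalizing each $H_a$, one sees that $\Xi=0$ means
  \[
    \sum_a\bigl(\sigma_2(H_a)\,I-(\tr H_a)H_a+H_a^2\bigr)=0 .
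  \]
  The trace of this equation is $(n-2)\sum\sigma_2(H_a)=0$. Therefore
  \begin{equation}\label{HH}
    \sum_aH_a^2=\sum_a(\tr H_a)H_a .
  \end{equation}

  If $n=2$, take instead $\Omega'=\ddb\varphi$. Then
  $\int\eta_f\wedge\Omega'=-\int\varphi\,(\ddb f)^2$ and the forms $q$
  make up a vector space. Separation gives $f^a$ with $\sum(f^a)^2=1$
  and $\sum\det H_a=0$. So \eqref{HH} follows from the Cayley--Hamilton
  theorem.

  Finally $\tr H_a=-\frac12\la_1(\om)f^a$, and differentiating
  $\sum(f^a)^2=1$ gives
  $\sum f^af^a_{j\bar k}=-\sum f^a_jf^a_{\bar k}$. Thus \eqref{HH} is
  the second equation of \eqref{EL}.
\end{proof}

\section{The case of a coadjoint orbit}\label{orbits}

Every coadjoint orbit of a compact semisimple group is a Fano manifold
with a K\"ahler--Einstein metric. Homogeneity plays no part in the
argument, so we work in the generality of Theorem \ref{main-2}. We need
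two classical facts about a compact K\"ahler manifold with
$\Ric\om=\om$. First, it is simply connected \cite{kobayashi}. Second,
if it has a nonzero holomorphic vector field, then $\la_1(\om)=2$ and
every first eigenfunction satisfies $f_{jk}=0$
\cite{matsushima,futaki}.

\begin{proof}[Proof of Theorem \ref{main-2}]
  Take $L=K_M^{-1}$. Suppose that $M=Y\times M'$. We may assume that $Y$
  is irreducible, of dimension $m$. If $\pi$ is the projection to $Y$,
  then $\pi^*[\theta]\cdot\alpha^{n-1}=\frac mn\alpha^n$. So Proposition
  \ref{upper} gives $\la_1\le2$.

  Conversely suppose that the K\"ahler--Einstein form $\om$ is maximal.
  If $n=1$, then $M=\PP^1$. If $n\ge2$, let
  $F=(f^1,\dots,f^N):M\to\R^N$ be given by Theorem \ref{structure}, and
  set
  \[
    \eta_{j\bar k}:=\sum_af^a_jf^a_{\bar k}.
  \]
  Since $f^a_{jl}=0$, we have
  $\nabla_l\eta_{j\bar k}=\sum f^a_jf^a_{l\bar k}$. The form $\ddb f^a$
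  is closed, so
  $g^{l\bar m}\nabla_{\bar m}f^a_{l\bar k}=(\Box f^a)_{\bar k}
  =-f^a_{\bar k}$. Therefore
  \[
    g^{l\bar m}\nabla_{\bar m}\nabla_l\,\eta_{j\bar k}
    =\sum_ag^{l\bar m}f^a_{j\bar m}f^a_{l\bar k}-\eta_{j\bar k},
  \]
  and this vanishes by \eqref{EL}. Pairing with $\eta$ and integrating
  gives $\nabla_l\eta=0$. Since $\eta$ is Hermitian, it is parallel. It
  is semipositive and nonzero.

  Differentiating $\sum(f^a)^2=1$ twice in holomorphic directions gives
  $\sum f^a_jf^a_k=0$. So the pull-back of the Euclidean metric by $F$
  is the Hermitian tensor $2\eta_{j\bar k}dz^jd\bar z^k$. By the de Rham
  theorem $M$ is a K\"ahler product $Y\times M'$, where $TY$ is the
  eigenbundle of a positive eigenvalue of $\eta$. The restriction of $F$
  to a slice $Y\times\{y'\}$ is then a homothetic immersion. Its second
  fundamental form is the Hessian of $F$, which has type $(1,1)$.

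  The last step is due to Ferus \cite{ferus}. By the Codazzi equation
  the covariant derivative of the second fundamental form is symmetric
  in its three arguments. Among three complex indices two have the same
  type, so this derivative vanishes. By the Gauss equation the curvature
  of $Y$ is parallel. Since $Y$ is compact and simply connected, it is a
  Hermitian symmetric space of compact type.
\end{proof}

\begin{Example}
  Let $M=\operatorname{SU}(3)/T$ be the manifold of complete flags in
  $\C^3$. Let $h_1,h_2$ be the pull-backs of the hyperplane class under
  the two projections to $\PP^2$. Then $c_1(M)=2(h_1+h_2)$, so
  $c_1^3=48$ and $h_1c_1^2=12$. Theorem \ref{main-2} and Proposition
  \ref{upper} give
  \[
    2<\Lambda(M,K_M^{-1})\le\frac94 .
  \]
  Thus the K\"ahler--Einstein metric, which is critical in its class by
  \cite{ajk}, is not maximal.
\end{Example}

\section{The case of a pencil}\label{pencil}

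Every projective manifold of dimension at least $2$ fibres over $\PP^1$
after blowing up the base locus of a pencil. We show that when the
fibres are small the bound of Proposition \ref{upper} is the exact value
of $\Lambda$.

\begin{teo}
  Let $n\ge2$ and let $\pi:M\to\PP^1$ be a surjective holomorphic map
  with connected fibres and general fibre $Z$. Set
  $L_m=L\otimes\pi^*\OO(m)$. Then for all large $m$
  \[
    \Lambda(M,L_m)=4n\,\frac{L^{n-1}\cdot Z}{L_m^n}.
  \]
  If $\pi$ has a critical point, no K\"ahler metric attains this value.
\end{teo}
\begin{proof}
  The inequality $\le$ is Proposition \ref{upper} with $Y=\PP^1$. Let
  $\beta\in2\pi c_1(\OO(1))$ be the round form, and let $x_1,x_2,x_3$ be
  the coordinates of the unit sphere. Then $\ddb x_b=-2x_b\beta$, and
  the eigenvalues of $-\Box_\beta$ are $0,2,6,\dots$. Fix a K\"ahler
  form $\om\in2\pi c_1(L)$ and put
  \begin{gather*}
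    \Omega_m=(\om+m\pi^*\beta)^{n-1}
    =\om^{n-1}+m(n-1)\,\om^{n-2}\wedge\pi^*\beta,\\
    \kappa=\om^{n-1}\wedge\pi^*\beta .
  \end{gather*}
  We claim that for large $m$
  \begin{equation}\label{claim}
    \int_M\eta_f\wedge\Omega_m\ge2\int_Mf^2\kappa
    \qquad\text{whenever }\int_Mf\kappa=0 .
  \end{equation}
  Since $\ddb(\pi^*x_b)\wedge\Omega_m=-2(\pi^*x_b)\kappa$, the functions
  $\pi^*x_b$ are eigenfunctions with eigenvalue $2$. So it is enough to
  consider $f$ that are $\kappa$-orthogonal to $1$ and to the
  $\pi^*x_b$.

  If the claim fails, then for a sequence $m\to\infty$ there are such
  functions $f_m$ with $\int f_m^2\kappa=1$ and
  $\int\eta_{f_m}\wedge\Omega_m<2$. They are bounded in $W^{1,2}(M)$.
  A weak limit $f$ satisfies
  \[
    \int f^2\kappa=1,\qquad \int\eta_f\wedge\om^{n-1}\le2,\qquad
    \int\eta_f\wedge\om^{n-2}\wedge\pi^*\beta=0 .
  \]
  By the last equation $f=u\circ\pi$ over the regular values of $\pi$.
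  Integration along the fibres gives $\int\eta_u\le2\int u^2\beta$. In
  particular $u\in W^{1,2}(\PP^1)$, since points have capacity zero. But
  $u$ is nonzero and orthogonal to $1,x_1,x_2,x_3$, so
  $\int\eta_u\ge6\int u^2\beta$. This contradiction proves
  \eqref{claim}.

  Let $\mu$ be the probability measure proportional to $\kappa$. By
  \eqref{claim}, $\la(\Omega_m,\mu)\ge2\,(L^{n-1}\cdot Z)/L_m^n$. Lemma
  \ref{degenerate} and Theorem \ref{main} now give the inequality $\ge$.

  Finally suppose that a K\"ahler form $\om'$ attains the value. By
  Proposition \ref{upper} the functions $x_b\circ a\circ\pi$ are first
  eigenfunctions of $\om'$ for some automorphism $a$ of $\PP^1$. This
  forces $\tr_{\om'}(a\pi)^*\beta=\la_1(\om')/4$ at every point. Hence
  $d\pi$ vanishes nowhere.
\end{proof}

\end{document}
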